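\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Conj}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf 1}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf A weighted energy approach to the invasion speed in the Swift--Hohenberg and Ginzburg--Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the invasion of the unstable state $0$ in the Swift--Hohenberg and complex Ginzburg--Landau equations, starting from a compactly supported datum. The marginal stability conjecture predicts that the disturbance advances at the spreading speed $c_*$ of the linearised equation.

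\noindent The upper bound on the speed is due to Collet and Eckmann. We prove the matching lower bound, for every nonzero datum and without any smallness assumption on the parameters. For bounded solutions in any dimension, the set of points where the solution has reached a fixed amplitude by time $t$, divided by $t$, converges to the ball of radius $c_*$. For general polynomial nonlinearities we show that the invasion cannot be slower than $c_*$ in any direction. No comparison principle is available. We use instead exponentially weighted energies, which yield a Lyapunov function as long as the leading edge has small amplitude, together with analytic continuation in the exponent of the weight. We end with some examples and with the questions that remain open.
\end{abstract}

\section{Introduction and main results}

\subsection{Motivation: invasion of an unstable state}

A localised disturbance of an unstable state grows, saturates and spreads. For the Fisher--KPP equation with nonnegative data it spreads at the speed given by the linearised equation, as Aronson and Weinberger proved in every dimension \cite{AW}. Their lower bound on the speed comes from a compactly supported subsolution.

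In 1983 Dee and Langer \cite{DL} predicted that the same rule holds for pattern forming equations, which have no comparison principle. The two standard test cases are the Swift--Hohenberg equation \cite{DL,BJ} and the complex Ginzburg--Landau equation \cite{NB},
\begin{align}
u_t&=\mu u-(1+\Delta)^2u-u^3,\label{SH3}\\
u_t&=u+(1+i\alpha)\Delta u-(1+i\beta)|u|^2u.\label{GL3}
\end{align}
This prediction is the part of the \emph{marginal stability conjecture} that concerns the speed. We refer to van Saarloos \cite{vS} for the formal, numerical and experimental evidence.

For small $\mu$, modulated fronts of \eqref{SH3} were constructed by Collet and Eckmann \cite{CE86} and by Eckmann and Wayne \cite{EW}. Eckmann and Schneider \cite{ES} proved the local stability of fronts faster than the linear speed, and Bricmont and Kupiainen \cite{BK} proved the local stability of fronts of \eqref{GL3} with $\alpha=\beta=0$. More recently Avery and Scheel \cite{AS} and Avery \cite{Av} established the selection of the linear speed, with its logarithmic correction, for broad classes of equations in dimension 1. These last results start from a spectrally stable front that travels without changing shape, and they concern an open set of steep data close to it.

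For arbitrary compactly supported data, the closest result is that of Collet and Eckmann \cite{CE02}: in dimension 1, a solution of \eqref{SH3} cannot spread faster than the linear speed. To our knowledge the opposite inequality was open. The difficulty is that the solution oscillates, so the nonlinear wake could cancel the growing modes ahead of it. Slower fronts do exist, even in the simplest case (see section \ref{slow}).

\subsection{Framework}

We consider, in any dimension $N\geq1$, the problem
\begin{equation}\label{P}\tag{P}
\begin{cases}
u_t=Lu+F(u), & t>0,\ x\in\R^N,\\
u(0,x)=u_0(x), & x\in\R^N,
\end{cases}
\end{equation}
where $L$ is one of the following operators, of order $2m=4$ and $2m=2$ respectively:
\begin{align}
L&=\mu-(1+\Delta)^2, && \mu>0,\quad u\text{ and }F\text{ real},\tag{SH}\\
L&=1+(1+i\alpha)\Delta, && \alpha\in\R,\quad u\text{ and }F\text{ complex}.\tag{GL}
\end{align}
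Throughout the paper we assume that
\begin{gather}
F\text{ is a polynomial in }(u,\bar u)\text{ and }F(u)=O(|u|^2)\text{ as }u\to0,\label{hF}\\
u_0\text{ is continuous and compactly supported, and }u_0\not\equiv0,\label{h0}\\
u\text{ is global and }|u|\leq M\text{ on }[0,\infty)\times\R^N\text{ for some }M>0.\label{hM}
\end{gather}
In our first theorem we also assume that
\begin{equation}\label{hS}
\re\big(\bar uF(u)\big)\leq0\quad\text{for all }u.
\end{equation}
Assumption \eqref{hF} says that $L$ is the linearisation at $0$. Assumption \eqref{hM} excludes unbounded growth; we check it for \eqref{SH3} and \eqref{GL3} in section \ref{cubic}. Assumption \eqref{hS} means that the nonlinearity saturates the instability, and it replaces the KPP condition.

In the weighted space $L^2(\R^N,e^{2\lambda\cdot x}dx)$ with $|\lambda|=r$, the linear equation has the growth rate
$$\sigma(r)=\mu+4r^2+8r^4\quad\text{in case (SH)},\qquad \sigma(r)=1+(1+\alpha^2)r^2\quad\text{in case (GL)}.$$
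The \emph{linear spreading speed} is
$$c_*=\min_{r>0}\frac{\sigma(r)}{r}=\frac{\sigma(r_*)}{r_*}=\sigma'(r_*).$$
The function $\sigma(r)/r$ is strictly decreasing on $(0,r_*]$ and strictly increasing on $[r_*,\infty)$. In cases (SH) and (GL) respectively, one finds
$$c_*=\frac{4}{3\sqrt3}\big(2+\sqrt{1+6\mu}\big)\big(\sqrt{1+6\mu}-1\big)^{1/2}\quad\text{and}\quad c_*=2\sqrt{1+\alpha^2}.$$

\subsection{Main results}

For $\delta>0$, the \emph{region invaded by time $t$} is
$$\Omega_\delta(t)=\Big\{x\in\R^N:\ \max_{0\leq s\leq t}|u(s,x)|\geq\delta\Big\}.$$

\begin{Th}\label{main}
Assume \eqref{hF}--\eqref{hS}. There exists $\delta_0>0$, depending only on $N$, $L$ and $F$, such that:
\begin{itemize}
\item[(i)] there is a constant $C$ with $|u(t,x)|\leq Ce^{-r_*(|x|-c_*t)}$ for all $t\geq0$ and $x\in\R^N$;
\item[(ii)] for every $\eps>0$, every sufficiently large $T$ and every unit vector $e$, there is a point $(t,x)$ with
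$$|t-T|+|x-c_*Te|\leq\eps T\quad\text{and}\quad|u(t,x)|>\delta_0;$$
\item[(iii)] for every $\delta\in(0,\delta_0]$, the set $\Omega_\delta(t)/t$ converges in the Hausdorff distance, as $t\to\infty$, to the closed ball of centre $0$ and radius $c_*$.
\end{itemize}
\end{Th}

Statement (i) is essentially the upper bound of \cite{CE02}. Statements (ii) and (iii) are new. In dimension 1 they show that the first time at which $|u|$ reaches $\delta$ somewhere in $[X,\infty)$ is $X/c_*+o(X)$ as $X\to\infty$.

\begin{Cor}\label{cor}
Let $u_0$ satisfy \eqref{h0}. The solution is global and bounded, and the conclusions of Theorem \ref{main} hold, in each of the following cases:
\begin{itemize}
\item equation \eqref{SH3} with $N\leq3$ and any $\mu>0$;
\item equation \eqref{GL3} with $N=1$ and any $\alpha,\beta\in\R$;
\item equation \eqref{GL3} with $\alpha=\beta=0$ and any $N$.
\end{itemize}
\end{Cor}

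Without \eqref{hS} the nonlinearity may push the front faster than $c_*$. Our second result is that it can never hold the front back.

\begin{Th}\label{general}
Assume only \eqref{hF}--\eqref{hM}. Then, for every unit vector $e$ and every $c<c_*$,
$$\limsup_{t\to\infty}\ \sup_{x\cdot e\geq ct}|u(t,x)|>0.$$
\end{Th}

These theorems determine the speed of the invasion. They do not describe the pattern left in the wake, and they do not assert that the amplitude stays above $\delta_0$ at every time (see section \ref{open}).

Our use of a weighted energy in the second step below is in the spirit of Bouhours and Nadin \cite{BN}. They use the energy with weight $e^{cz}$ as a Lyapunov function in the frame moving at speed $c$, and they read the possibility of propagation from that energy. We let the exponent of the weight vary, and we allow it to be complex. The proof has two steps.
\begin{itemize}
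\item We first find the exact growth rate of the weighted norms of $u$. The amplitudes of the growing modes form a holomorphic function $\Phi$ of the exponent. If the wake cancelled an open set of these modes, $\Phi$ would vanish identically. We show that $u$ would then vanish on a half-space, which is impossible.
\item This gives only an amplitude $e^{-o(t)}$ at the leading edge. To reach a fixed amplitude, we show that the weighted energy, divided by the weighted mass, is a Lyapunov function as long as the leading edge is small. Its dissipation would then tend to $0$ on long time intervals, and this contradicts an uncertainty inequality.
\end{itemize}

\noindent\textbf{Organisation of the paper}

\medskip\noindent
The weighted energies are introduced in section \ref{energies}. The growth of the weighted norms is determined in section \ref{growth}. In section \ref{amplitude} we bound the amplitude from below and prove Theorems \ref{main} and \ref{general}. Section \ref{examples} contains the proof of Corollary \ref{cor} and a discussion.

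\section{Exponentially weighted energies}\label{energies}

Exponentially weighted energies go back to Fife and McLeod \cite{FM}. They were developed for gradient systems by Muratov \cite{Mu}, by Lucia, Muratov and Novaga \cite{LMN} and by Risler \cite{Ri}, and for moving habitats in \cite{BN}. All these works use the exact gradient structure of a second order equation in a moving frame. Problem \eqref{P} has no such structure in general, so we keep only the quadratic part of the energy and estimate the rest. We divide it by the mass, as in the classical proofs of backward uniqueness \cite{AN,BT}.

\medskip
By \eqref{hF} and \eqref{hM} we can fix $K\geq1$ such that
\begin{equation}\label{K}
|F(u)|\leq K\min\{|u|,|u|^2\}\quad\text{on the range of }u.
\end{equation}
For $\lambda\in\R^N$ we write $\|w\|_\lambda=\|e^{\lambda\cdot x}w\|_{L^2}$, and we set
$$A(\lambda,t)=\|u(t)\|_\lambda,\qquad \ell(\lambda,t)=\log A(\lambda,t).$$
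By H\"older's inequality, $\ell$ is convex in $\lambda$. For $\nu\in\C^N$ let
$$\hat u(\nu,t)=\int_{\R^N}e^{\nu\cdot x}u(t,x)\,dx,\qquad \hat F(\nu,t)=\int_{\R^N}e^{\nu\cdot x}F(u(t,x))\,dx,$$
and let $p(\nu)$ be the polynomial obtained from $L$ by replacing $\Delta$ with $\nu\cdot\nu$. Then
\begin{equation}\label{ode}
\partial_t\hat u=p(\nu)\hat u+\hat F,\qquad |\hat F(\lambda+ik,t)|\leq KA(\lambda/2,t)^2.
\end{equation}
The function $k\mapsto\hat u(\lambda+ik,t)$ is the Fourier transform of $v=e^{\lambda\cdot x}u$, with the convention $\int e^{ik\cdot x}v\,dx$.

Write $\lambda=re$ with $r>0$ and $|e|=1$, and let $k'=k-(k\cdot e)e$. A direct computation gives
$$\re p(\lambda+ik)=\sigma(r)-H_\lambda(k),$$
where
$$H_\lambda(k)=\begin{cases}\big(|k|^2-1-3r^2\big)^2+4r^2|k'|^2&\text{in case (SH)},\\ |k+\alpha\lambda|^2&\text{in case (GL)}.\end{cases}$$
We put $k_r=\sqrt{1+3r^2}$ in case (SH) and $k_r=-\alpha r$ in case (GL).

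\begin{Lemma}\label{symbol}
\begin{itemize}
\item[(a)] The zeros of $H_\lambda$ are $\pm k_re$ in case (SH) and $k_re$ in case (GL). Every $k\in\R^N$ can be joined to a zero by a path along which $H_\lambda$ does not increase.
\item[(b)] One has $H_\lambda(k)\geq\min\{1,4r^2\}|k'|^2$, and $H_\lambda$ has no critical value in the interval $(0,\min\{1,4r^2\})$.
\item[(c)] The set $\{k:\re p(\lambda+ik)>-2K\}$ has measure at most $C(1+r)^N$.
\end{itemize}
\end{Lemma}

\noindent\textbf{Proof}: Case (GL) is clear. In case (SH), for (a) we first rotate $k$ towards the axis $\R e$ with $|k|$ fixed, and then move along this axis. For (b), the only possible nonzero critical values are $(1+3r^2)^2$ and $4r^2(1+2r^2)$. For (c), the inequality $H_\lambda(k)<\sigma(r)+2K$ forces $|k|\leq C(1+r)$. \fin

By \eqref{K}, $u$ solves a linear equation $u_t=Lu+Wu$ with $|W|\leq K$. Standard linear theory shows that $v$ is continuous in $L^2$ for $t\geq0$ and smooth with values in every $H^s$ for $t>0$. It also gives
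\begin{equation}\label{apriori}
A(\lambda,t)\leq e^{(\sigma(|\lambda|)+K)t}A(\lambda,0),
\end{equation}
and, locally uniformly in $\lambda$,
\begin{equation}\label{smoothing}
\|v(t+1)\|_{L^\infty}\leq CA(\lambda,t),\qquad \sup_{0\leq t\leq1}\|v(t)\|_{L^\infty}\leq C\|v(0)\|_{L^\infty}.
\end{equation}
For $|x|\geq C_0t$ we have
$$e^{2r_*|x|}\leq e^{-2C_0t}e^{2(r_*+1)|x|}\leq e^{-2C_0t}\sum_{j,\pm}e^{\pm2\sqrt N(r_*+1)x_j}.$$
By \eqref{apriori} we can therefore fix $C_0$ such that
\begin{equation}\label{tail}
\int_{|x|\geq C_0t}e^{2r_*|x|}|u(t,x)|^2dx\leq C\quad\text{for all }t\geq0.
\end{equation}
We define the growth exponent
$$\Lambda(\lambda)=\max\Big\{0,\ \limsup_{t\to\infty}\frac{\ell(\lambda,t)}{t}\Big\}.$$
It is finite and convex, hence continuous. By \eqref{hM} and \eqref{tail}, $\Lambda(0)=0$. It follows that
\begin{equation}\label{ratio}
r\mapsto\Lambda(re)/r\ \text{ is nondecreasing on }(0,\infty).
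\end{equation}

We also denote by $H_\lambda$ the self-adjoint Fourier multiplier with symbol $H_\lambda(k)$. The \emph{weighted energy} of $u$ is $\langle H_\lambda v,v\rangle$. For $L=1+\partial_x^2$ and $c=2\lambda$ it equals $\int e^{cx}(|u_x|^2-\frac{c^2}4|u|^2)\,dx$. Up to a factor $2$ and a multiple of the weighted mass, this is the quadratic part of the functional $E_c$ of \cite{BN}. When $u(t)\not\equiv0$ we set
$$Q=\frac{\langle H_\lambda v,v\rangle}{\|v\|_{L^2}^2}\geq0,\qquad G=\frac{\|(H_\lambda-Q)v\|_{L^2}}{\|v\|_{L^2}},\qquad \omega=\frac{\|F(u)\|_\lambda}{\|u\|_\lambda}.$$

\begin{Lemma}\label{identities}
For $t>0$, as long as $u(t)\not\equiv0$,
\begin{equation}\label{dQ}
\big|\partial_t\ell-\sigma(|\lambda|)+Q\big|\leq\omega,\qquad \partial_tQ\leq-2G^2+2G\omega.
\end{equation}
\end{Lemma}

\noindent\textbf{Proof}: We have $v_t=(\sigma-H_\lambda+iJ)v+f$, where $f=e^{\lambda\cdot x}F(u)$ and $J$ is a Fourier multiplier with real symbol. Taking the real part of the scalar product with $v$ gives the first inequality. Since $(H_\lambda-Q)v$ is orthogonal to $v$,
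$$\|v\|_{L^2}^2\,\partial_tQ=2\re\langle(H_\lambda-Q)v,v_t\rangle=-2\|(H_\lambda-Q)v\|_{L^2}^2+2\re\langle(H_\lambda-Q)v,f\rangle,$$
which gives the second. \fin

\section{Growth of the weighted norms}\label{growth}

In this section we prove that a solution whose weighted norms grow no faster than the linear theory allows must grow at exactly that rate.

\begin{Prop}\label{rates}
Assume \eqref{hF}--\eqref{hM}, and let $e$ be a unit vector such that
\begin{equation}\label{Ue}
\Lambda(r_*e)\leq c_*r_*.
\end{equation}
Then
$$\lim_{t\to\infty}\frac{\ell(re,t)}{t}=\begin{cases}c_*r&\text{if }0<r\leq r_*,\\ \sigma(r)&\text{if }r\geq r_*.\end{cases}$$
\end{Prop}

\subsection{The amplitudes of the growing modes}

On the open set
$$\U=\big\{\nu\in\C^N:\ \re p(\nu)>2\Lambda(\tfrac12\re\nu)\big\}$$
we define
$$\Phi(\nu)=\hat u(\nu,0)+\int_0^\infty e^{-p(\nu)s}\hat F(\nu,s)\,ds.$$
An identity of this form was used by Berestycki, Brunet and Derrida \cite{BBD} to compute the position of Fisher--KPP fronts. In that setting the solution is positive. Here the main point is to show that $\Phi$ does not vanish identically.

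\begin{Lemma}\label{holo}
The function $\Phi$ is holomorphic in $\U$, and $e^{-p(\nu)t}\hat u(\nu,t)\to\Phi(\nu)$ locally uniformly in $\U$ as $t\to\infty$.
\end{Lemma}

\noindent\textbf{Proof}: Let $\nu_0\in\U$, $\lambda_0=\re\nu_0$ and $\eps>0$. Choose a simplex around $\lambda_0/2$ on whose vertices $\Lambda<\Lambda(\lambda_0/2)+\eps$. By convexity of $\ell$, we have $A(\lambda/2,t)\leq Ce^{(\Lambda(\lambda_0/2)+\eps)t}$ for all $\lambda$ near $\lambda_0$. If $\eps$ is small, \eqref{ode} shows that the integral defining $\Phi$ converges uniformly near $\nu_0$. Its integrand is entire in $\nu$, and both claims follow from Duhamel's formula. \fin

The next Lemma bounds a weighted norm by the square of the norm with half the exponent, provided that the growing modes are absent.

\begin{Lemma}\label{doubling}
Let $\lambda\neq0$, $\eps>0$, $\gamma\geq2\eps$ and $b>0$. Assume that
$$A(\lambda/2,t)^2\leq b\,e^{(\gamma-2\eps)t}\quad\text{for all }t\geq0,$$
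and that $\Phi(\lambda+ik)=0$ whenever $\re p(\lambda+ik)>\gamma-\eps$. Then
$$\sup_{t\geq0}e^{-\gamma t}A(\lambda,t)\leq4A(\lambda,0)+C\eps^{-1}(1+|\lambda|)^{N/2}\,b,$$
where $C$ depends only on $N$, $L$ and $K$.
\end{Lemma}

\noindent\textbf{Proof}: Write $\nu=\lambda+ik$ and $S(k)=\re p(\nu)$. We split the frequencies into three sets.

If $S(k)>\gamma-\eps$, then $\nu\in\U$ and $\Phi(\nu)=0$. Hence, by \eqref{ode},
$$|\hat u(\nu,t)|=\Big|\int_t^\infty e^{p(\nu)(t-s)}\hat F(\nu,s)\,ds\Big|\leq\frac{Kb}{\eps}\,e^{\gamma t}.$$
If $-2K<S(k)\leq\gamma-\eps$, Duhamel's formula on $[0,t]$ gives
$$|\hat u(\nu,t)|\leq e^{\gamma t}\Big(|\hat u(\nu,0)|+\frac{Kb}{\eps}\Big).$$
By Lemma \ref{symbol}(c), these two sets have total measure at most $C(1+|\lambda|)^N$.

On the set where $S(k)\leq-2K$ we use Duhamel's formula in $L^2$, with the bound $\|F(u)\|_\lambda\leq KA$. The contribution of this set to $A(\lambda,t)$ is at most
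$$A(\lambda,0)+K\int_0^te^{-2K(t-s)}A(\lambda,s)\,ds\leq A(\lambda,0)+\frac12e^{\gamma t}\sup_{s\leq t}e^{-\gamma s}A(\lambda,s).$$
We add the contributions by Plancherel's theorem and absorb the last term, which is finite by \eqref{apriori}. \fin

We apply this Lemma with $\gamma=\gamma_0+3\eps$, where $\gamma_0\geq2\Lambda(\lambda/2)$, and let $\eps\to0$. If $\gamma_0\geq\sigma(|\lambda|)$, the assumption on $\Phi$ is void. Therefore
\begin{equation}\label{upper}
\Lambda(\lambda)\leq\max\{\sigma(|\lambda|),\,2\Lambda(\lambda/2)\}.
\end{equation}
The choice $\gamma_0=2\Lambda(\lambda/2)$ gives
\begin{equation}\label{vanish}
\Phi=0\ \text{ on }\ \U\cap(\lambda+i\R^N)\quad\Longrightarrow\quad\Lambda(\lambda)\leq2\Lambda(\lambda/2).
\end{equation}

\subsection{The growing modes cannot be cancelled}

We now assume \eqref{Ue}. By \eqref{ratio}, $\Lambda(re)\leq c_*r$ for $r\leq r_*$. Recall that $\sigma(r)/r$ is strictly increasing for $r\geq r_*$. By \eqref{upper} and induction on the intervals $(2^jr_*,2^{j+1}r_*]$, we obtain
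\begin{equation}\label{gap}
2\Lambda(re/2)<\sigma(r)\quad\text{and}\quad\Lambda(re)\leq\sigma(r)\qquad\text{for all }r>r_*.
\end{equation}
In particular the curve $\Gamma=\{(r+ik_r)e:\ r>r_*\}$ lies in $\U$. Let $\U_0$ be the connected component of $\U$ that contains it.

\begin{Lemma}\label{nonzero}
The function $\Phi$ is not identically zero in $\U_0$.
\end{Lemma}

\noindent\textbf{Proof}: Suppose that $\Phi\equiv0$ in $\U_0$, and let $r>r_*$. By Lemma \ref{symbol}(a), every point of $\U\cap(re+i\R^N)$ is joined within $\U$ to $\Gamma$ or, in case (SH), to the complex conjugate of $\Gamma$. In case (SH) the solution is real, so $\Phi(\bar\nu)=\overline{\Phi(\nu)}$. In both cases we conclude that
\begin{equation}\label{allzero}
\Phi=0\ \text{ on }\ \U\cap(re+i\R^N)\qquad\text{for all }r>r_*.
\end{equation}
By \eqref{vanish} and induction, $\Lambda(re)\leq c_*r$ for all $r>0$.

We next make this bound quantitative. Put $c=c_*+1$ and $\gamma(r)=cr-2$, and fix $r_1>\max\{r_*,4\}$. For $r\geq r_1$ we have $\gamma(r)>c_*r$ and $\gamma(r)\geq2$, so
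$$b(r):=\sup_{t\geq0}e^{-\gamma(r)t}A(re,t)<\infty.$$
Since $2\gamma(r/2)=\gamma(r)-2$, we can use \eqref{allzero} and Lemma \ref{doubling} with $\eps=1$ to get
$$b(r)\leq4A(re,0)+Cr^{N/2}\,b(r/2)^2\qquad\text{for }r\geq2r_1.$$
As $u_0$ has compact support, $A(re,0)\leq Ce^{R_0r}$ for some $R_0>0$. The numbers $\beta_j=2^{-j}\log^+b(2^jr_1)$ therefore satisfy
$$\beta_j\leq\max\{R_0r_1,\beta_{j-1}\}+C(1+j)2^{-j}\qquad\text{for }j\geq1,$$
and so they are bounded. Thus there is a constant $R$ such that
$$\|u(t)\|_{re}\leq e^{r(ct+R)}\qquad\text{for all }t\geq0\text{ and }r=2^jr_1,\ j\geq0.$$
Letting $j\to\infty$, we find that $u(t,x)=0$ whenever $x\cdot e>ct+R$.

A bounded solution of a semilinear parabolic system with constant coefficients and polynomial nonlinearity is real analytic in $x$ at each positive time \cite{TB}. Hence $u(t)\equiv0$ for all $t>0$. Letting $t\to0$ gives $u_0\equiv0$, which contradicts \eqref{h0}. \fin

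\noindent\textbf{Proof of Proposition \ref{rates}}: The upper bounds are given by \eqref{ratio} and \eqref{gap}.

Let $r>r_*$ and $\eps>0$. A holomorphic function that vanishes on a nonempty relatively open subset of $re+i\R^N$ vanishes on the whole connected component. By Lemma \ref{nonzero} there is therefore a small closed ball of frequencies $k$, close to $k_re$, on which
$$re+ik\in\U_0,\qquad\Phi(re+ik)\neq0,\qquad\re p(re+ik)\geq\sigma(r)-\eps.$$
By Lemma \ref{holo} and Plancherel's theorem, $A(re,t)\geq\kappa e^{(\sigma(r)-\eps)t}$ for some $\kappa>0$ and all large $t$. This proves the Proposition for $r>r_*$.

For $0<r\leq r_*<r'<r''$, convexity gives
$$\ell(re,t)\geq\ell(r'e,t)-\frac{r'-r}{r''-r'}\big(\ell(r''e,t)-\ell(r'e,t)\big).$$
We divide by $t$, let $t\to\infty$, and then let $r',r''\to r_*$. We obtain
$$\liminf_{t\to\infty}\frac{\ell(re,t)}{t}\geq\sigma(r_*)-(r_*-r)\sigma'(r_*)=c_*r,$$
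which completes the proof. \fin

\section{On the amplitude of the leading edge}\label{amplitude}

Proposition \ref{rates} does not exclude that $u$ tends slowly to $0$ near the leading edge. The following result does.

\begin{Prop}\label{loud}
There exists $\delta_0>0$, depending only on $N$, $L$ and $F$, with the following property. Assume \eqref{hF}--\eqref{hM}, and suppose that \eqref{Ue} holds for all directions in a relatively open subset $\Sigma$ of the unit sphere. Let $e\in\Sigma$, $c\in(0,c_*)$ and $\eps>0$. Then, for every sufficiently large $T$, there is a point $(t,x)$ with
$$T\leq t\leq(1+\eps)T,\qquad x\cdot e\geq cT,\qquad|u(t,x)|>\delta_0.$$
\end{Prop}

The proof relies on two inequalities, which we establish first. Neither involves the time variable.

\subsection{The dissipation controls the nonlinearity}

The first inequality allows us to absorb the term $G\omega$ in \eqref{dQ}.

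\begin{Lemma}\label{hardy}
There exist $Q_0\in(0,\min\{1,r_*^2\})$ and $C_1>0$, depending only on $N$ and $L$, with the following property. Let $r_*/2\leq|\lambda|\leq r_*$, $Q\in[0,Q_0]$ and $\delta>0$. Let $v=e^{\lambda\cdot x}u\in H^{2m}(\R^N)$, and put $u^\flat=u\one_{\{|u|\leq\delta\}}$ and $u^\sharp=u-u^\flat$. Then
$$\big\||u^\flat|^2\big\|_\lambda\leq C_1\delta\Big(\|(H_\lambda-Q)v\|_{L^2}+\|u^\sharp\|_\lambda\Big).$$
\end{Lemma}

\noindent\textbf{Proof}: By rotation we take $\lambda=re_1$ and write $k=(k_1,k')$. When $N=1$ the variable $k'$ is absent and the cut-off $\chi$ below equals $1$. Put $\theta=r_*/6$, so that $r-\theta\geq2\theta$.

\emph{Step 1: factorisation.} As a polynomial in $k_1$, $H_\lambda-Q$ is monic of degree $2m$:
$$H_\lambda(k)-Q=\prod_{j=1}^{2m}(k_1-\xi_j),\qquad\xi_j=\xi_j(k',Q,r).$$
All its roots are real when $k'=0$ and $Q=0$. By continuity of the roots, we can choose $\rho>0$ and then $Q_0>0$ so small that
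$$|\im\xi_j|\leq\frac{\theta}{4m}\qquad\text{for }k'\in\C^{N-1},\ |k'|\leq2\rho,\ \ Q\in[0,Q_0],\ \ r\in[r_*/2,r_*].$$
By Lemma \ref{symbol}(b), after decreasing $Q_0$ we also have $H_\lambda(k)-Q\geq Q_0$ for real $k$ with $|k'|\geq\rho/2$. Fix a smooth function $\chi(k')$, with values in $[0,1]$, supported in $\{|k'|\leq\rho\}$ and equal to $1$ on $\{|k'|\leq\rho/2\}$.

\emph{Step 2: an approximate reproducing operator.} For $R>0$ define
$$\Pi_R(k)=\prod_{j=1}^{2m}\big(1-e^{iR(k_1-\xi_j)}\big),\qquad m_R(k)=\chi(k')\big(1-\Pi_R(k)\big).$$
Let $\K_Rw$ be obtained by applying the Fourier multiplier $m_R$ to $e^{rx_1}w$ and dividing the result by $e^{rx_1}$. We claim that, with $C_2\geq1$ depending only on $N$ and $L$,
\begin{gather}
\|\K_Rw\|_{L^\infty}\leq C_2e^{-2\theta R}\|w\|_{L^\infty},\qquad\|\K_Rw\|_\lambda\leq C_2e^{\theta R}\|w\|_\lambda,\label{K1}\\
\|u-\K_Ru\|_\lambda\leq C_2e^{\theta R}\|(H_\lambda-Q)v\|_{L^2}.\label{K2}
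\end{gather}
Expanding the product, we find
$$m_R(k)=\sum_{l=1}^{2m}(-1)^{l+1}\chi(k')\,s_l(k')\,e^{ilRk_1},$$
where $s_l$ is the $l$-th elementary symmetric function of the numbers $e^{-iR\xi_j}$. Being symmetric in the roots, $s_l$ is holomorphic in $k'$, and $|s_l|\leq Ce^{\theta R}$ for $|k'|\leq2\rho$. By the Cauchy estimates, $(-1)^{l+1}\chi s_l$ is the Fourier transform of a function $\phi_l$ with $\|\phi_l\|_{L^1(\R^{N-1})}\leq Ce^{\theta R}$. The factor $e^{ilRk_1}$ acts as a translation by $lR$ in $x_1$, so
$$\K_Rw(x)=\sum_{l=1}^{2m}e^{-lrR}\big(\phi_l*w(x_1-lR,\cdot)\big)(x').$$
This gives \eqref{K1}. Next, $1-m_R=(1-\chi)+\chi\Pi_R$, and $|1-e^{iRz}|\leq R|z|e^{R|\im z|}$ for $z\in\C$. Hence, for real $k$,
$$|1-m_R(k)|\leq\big(Q_0^{-1}+R^{2m}e^{\theta R/2}\big)\,|H_\lambda(k)-Q|,$$
which gives \eqref{K2}.

\emph{Step 3: decomposition by amplitude.} For $j\geq0$ let
$$E_j=\{2^{-j-1}\delta<|u|\leq2^{-j}\delta\},$$
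and define $R_j>0$ by $C_2e^{-2\theta R_j}=2^{-j-2}$. Then $e^{\theta R_j}=C2^{j/2}$. By \eqref{K1}, $|\K_{R_j}u^\flat|\leq|u|/2$ on $E_j$, and therefore
$$|u|\leq2\,|u-\K_{R_j}u|+2\,|\K_{R_j}u^\sharp|\qquad\text{on }E_j.$$
Using \eqref{K1} and \eqref{K2} we deduce that
$$\big\||u|^2\one_{E_j}\big\|_\lambda\leq2^{-j}\delta\,\|u\one_{E_j}\|_\lambda\leq C2^{-j/2}\delta\Big(\|(H_\lambda-Q)v\|_{L^2}+\|u^\sharp\|_\lambda\Big).$$
Summing over $j$ proves the Lemma. \fin

\subsection{A lower bound on the dissipation}

The second inequality is an uncertainty principle, proved by a commutator argument in the spirit of Mourre \cite{Mo}. Let $V$ be the variance of the probability density $|v|^2/\|v\|_{L^2}^2$, that is, the mean squared distance to its barycentre $\bar x$. Differentiating $\ell$ twice in $\lambda$ gives
\begin{equation}\label{variance}
\Delta_\lambda\ell=2V.
\end{equation}

\begin{Lemma}\label{uncertainty}
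Let $0<d_0\leq Q_0/4$. There exists $\kappa>0$ such that, if $r_*/2\leq|\lambda|\leq r_*$ and $d_0/2\leq Q\leq2d_0$, then
$$G^2(1+V)\geq\kappa.$$
\end{Lemma}

\noindent\textbf{Proof}: We normalise $\|v\|_{L^2}=1$ and let $g$ be the unitary Fourier transform of $v(\bar x+\cdot)$. Then
$$\|g\|_{L^2}=1,\qquad\|\nabla g\|_{L^2}^2=V,\qquad\|(H_\lambda-Q)g\|_{L^2}=G.$$
Choose $\zeta\in C_c^\infty((0,Q_0))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[d_0/4,3d_0]$. By Lemma \ref{symbol}(b), the vector field
$$X=\zeta(H_\lambda)\,\frac{\nabla H_\lambda}{|\nabla H_\lambda|^2}$$
is smooth and compactly supported, with $C^1$ norm bounded uniformly in $\lambda$. Since $X\cdot\nabla(H_\lambda-Q)=\zeta(H_\lambda)$, an integration by parts gives
$$\int\zeta(H_\lambda)|g|^2=-\int(H_\lambda-Q)\operatorname{div}\big(X|g|^2\big)\leq CG\big(1+\sqrt V\big).$$
Where $\zeta(H_\lambda)\neq1$ we have $|H_\lambda-Q|\geq d_0/4$, so $\int(1-\zeta(H_\lambda))|g|^2\leq CG^2$. Adding the two estimates, we get $1\leq CG(1+\sqrt V)+CG^2$, and the Lemma follows. \fin

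\noindent\textbf{Proof of Proposition \ref{loud}}: Let $K_0$ be such that $|F(u)|\leq K_0|u|^2$ for $|u|\leq1$. We choose $\delta_0\in(0,1]$ with
$$K_0\delta_0\leq Q_0/4,\qquad C_1K_0\delta_0\leq1/4.$$
Suppose that, along a sequence $T\to\infty$,
\begin{equation}\label{quiet}
|u(t,x)|\leq\delta_0\qquad\text{for }T\leq t\leq(1+\eps)T\text{ and }x\cdot e\geq cT.
\end{equation}
We split $[T,(1+\eps)T]$ into four consecutive intervals $J_1,\dots,J_4$ of equal length.

\emph{Step 1: choice of the weights.} Let $\mathcal C=\{re':\ 0<r<r_*,\ e'\in\Sigma\}$. By Proposition \ref{rates}, the convex functions $\ell(\cdot,t)/t$ converge pointwise on this open set, and hence locally uniformly:
\begin{equation}\label{linear}
\ell(\lambda,t)=c_*|\lambda|\,t+o(t)\qquad\text{locally uniformly in }\lambda\in\mathcal C.
\end{equation}
Put $d(r)=\sigma(r)-c_*r$, which is positive for $r<r_*$ and vanishes at $r_*$. Fix $r_0\in(r_*/2,r_*)$ such that $d_0:=d(r_0)\leq Q_0/4$. Let $\eta=r_0/2$ and $c'\in(c,c_*)$. We choose a closed ball $D$ centred at $r_0e$ so small that $D$ and $D-\eta e$ lie in $\mathcal C$ and, for all $\lambda\in D$,
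$$|\lambda|\geq\frac{r_*}2,\qquad\frac23d_0\leq d(|\lambda|)\leq\frac43d_0,\qquad c_*\big(|\lambda|-|\lambda-\eta e|\big)\geq c'\eta.$$
All the estimates below are uniform in $\lambda\in D$ and $t\in[T,(1+\eps)T]$.

\emph{Step 2: the Lyapunov inequality.} We define $u^\flat$ and $u^\sharp$ with $\delta=\delta_0$. By \eqref{quiet}, $|u^\sharp|\leq e^{\eta(cT-x\cdot e)}|u|$. Thus \eqref{linear} gives, for some $\gamma>0$ and large $T$,
$$\frac{\|u^\sharp\|_\lambda}{\|u\|_\lambda}\leq e^{\eta cT}\,\frac{A(\lambda-\eta e,t)}{A(\lambda,t)}\leq e^{\eta cT-\eta c't+o(T)}\leq e^{-\gamma T}.$$
Since $|F(u)|\leq K_0|u^\flat|^2+K|u^\sharp|$, we always have
\begin{equation}\label{om1}
\omega\leq Q_0/4+Ke^{-\gamma T}.
\end{equation}
At the times when $Q\leq Q_0$, Lemma \ref{hardy} and \eqref{dQ} give the stronger estimates
\begin{equation}\label{lyap}
\omega\leq G/4+Ce^{-\gamma T},\qquad\partial_tQ\leq-G^2+Ce^{-2\gamma T}.
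\end{equation}

\emph{Step 3: the dissipation is small.} Averaging the first inequality of \eqref{dQ} and using \eqref{linear}, we get, for $i=1,\dots,4$,
\begin{equation}\label{avg}
\Big|\frac1{|J_i|}\int_{J_i}Q\,dt-d(|\lambda|)\Big|\leq\frac1{|J_i|}\int_{J_i}\omega\,dt+o(1).
\end{equation}
By \eqref{om1}, the average of $Q$ on $J_1$ is at most $Q_0/3+Q_0/4+o(1)$. Hence $Q\leq2Q_0/3$ at some time in $J_1$. By \eqref{lyap} and continuity, $Q$ stays below $Q_0$ from that time until $(1+\eps)T$. So \eqref{lyap} holds on $J_2\cup J_3\cup J_4$.

On this union, $Q$ is nonincreasing up to an error $o(1)$, and $\int G^2dt\leq Q_0+o(1)$. The Cauchy--Schwarz inequality and \eqref{lyap} then give $\int\omega\,dt=O(\sqrt T)$. By \eqref{avg}, the averages of $Q$ on $J_2$ and on $J_4$ are both equal to $d(|\lambda|)+o(1)$. Since $J_3$ lies between $J_2$ and $J_4$, we conclude that
$$Q=d(|\lambda|)+o(1)\qquad\text{uniformly on }J_3.$$
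Integrating \eqref{lyap} over $J_3$, we obtain
\begin{equation}\label{small}
\sup_{\lambda\in D}\int_{J_3}G^2\,dt\to0\qquad\text{as }T\to\infty.
\end{equation}

\emph{Step 4: the dissipation is not small.} Let $\varphi\in C_c^\infty(\mathcal C)$ be nonnegative and equal to $1$ on $D$. By \eqref{variance} and \eqref{linear},
$$2\int_DV\,d\lambda\leq\int\varphi\,\Delta_\lambda\ell\,d\lambda=\int\ell\,\Delta\varphi\,d\lambda\leq CT.$$
Thus for each large $T$ there is $\lambda\in D$ such that $\int_{J_3}(1+V)\,dt\leq CT^2$. By Step 3, $d_0/2\leq Q\leq2d_0$ on $J_3$. For this $\lambda$, Lemma \ref{uncertainty} and the Cauchy--Schwarz inequality give
$$\int_{J_3}G^2\,dt\geq\kappa\int_{J_3}\frac{dt}{1+V}\geq\frac{\kappa\,|J_3|^2}{CT^2}=\frac{\kappa\,\eps^2}{16\,C}.$$
This contradicts \eqref{small}. \fin

\subsection{Proofs of the main theorems}

\noindent\textbf{Proof of Theorem \ref{main}}: By \eqref{hS} and the positivity of $H_\lambda$, we have $\partial_tA^2\leq2\sigma(|\lambda|)A^2$. Hence
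$$A(r_*e,t)\leq Ce^{c_*r_*t}\qquad\text{for every unit vector }e.$$
Together with \eqref{smoothing}, this gives (i). It also gives \eqref{Ue} in every direction, so Proposition \ref{loud} applies with $\Sigma$ equal to the whole sphere.

Fix $e$ and a small $\eps'>0$, and apply Proposition \ref{loud} with $c=(1-\eps')c_*$ and with $\eps'$ in place of $\eps$. For large $T$ we get a point with
$$T\leq t\leq(1+\eps')T,\qquad x\cdot e\geq(1-\eps')c_*T,\qquad|u(t,x)|>\delta_0.$$
By (i), $|x|\leq(1+\eps')c_*T+C$. Therefore $|x-c_*Te|\leq C\sqrt{\eps'}\,T$ for large $T$. Taking $\eps'$ small, and letting $e$ range over a sufficiently fine finite subset of the sphere, we obtain (ii).

By (i), $\Omega_\delta(t)$ is contained in the ball of radius $c_*t+C$, where $C$ depends on $\delta$. Conversely, let $\eps\in(0,1)$, $s\in[\eps,1]$ and $|e|=1$. For large $t$, statement (ii) with $T=st/(1+\eps)$ gives a point of $\Omega_\delta(t)$ within distance $(1+c_*)\eps t$ of $sc_*te$. As $\eps$ is arbitrary, this proves (iii). \fin

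\noindent\textbf{Proof of Theorem \ref{general}}: We may take $c>0$. Suppose that
$$h(t):=\sup_{x\cdot e\geq ct}|u(t,x)|\to0\qquad\text{as }t\to\infty.$$
Let $\Sigma$ be the set of unit vectors $e'$ with $C_0|e'-e|<c_*-c$, where $C_0$ is the constant in \eqref{tail}. Let $e'\in\Sigma$ and $\lambda=r_*e'$. By \eqref{K},
$$\frac12\partial_tA^2\leq\big(\sigma(r_*)+Kh(t)\big)A^2+K\int_{x\cdot e<ct}e^{2\lambda\cdot x}|u|^2dx.$$
In the last integral, the region $|x|\geq C_0t$ contributes at most a constant, by \eqref{tail}. In the remaining region we have $\lambda\cdot x\leq r_*(c+C_0|e'-e|)t$. So the integral is at most $Ce^{2c_*r_*t}$, and Gronwall's lemma gives $\Lambda(r_*e')\leq c_*r_*$.

We can thus apply Proposition \ref{loud}, with a speed $c''\in(c,c_*)$ and with $\eps$ such that $(1+\eps)c<c''$. It yields arbitrarily large times $t$ with $h(t)>\delta_0$, which is a contradiction. \fin

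\section{Examples and discussion}\label{examples}

\subsection{The cubic equations}\label{cubic}

Equations \eqref{SH3} and \eqref{GL3} satisfy \eqref{hF} and \eqref{hS}, so only \eqref{hM} has to be checked. Such bounds are classical (see \cite{MS} for dimension 1), and we include the short argument.

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}}: When $\alpha=\beta=0$, the maximum principle applied to $|u|^2$ gives $|u|\leq\max\{1,\|u_0\|_{L^\infty}\}$.

In the two other cases, $a:=N/(4m)<1/2$. Let $\psi_y(x)=\exp(-\sqrt{1+|x-y|^2})$. Each derivative of $\psi_y$ is bounded by a multiple of $\psi_y$, so integration by parts gives
$$\frac{d}{dt}\int\psi_y|u|^2\leq C\int\psi_y|u|^2-2\int\psi_y|u|^4.$$
By Jensen's inequality, the norm $\|u(t)\|_{\rm ul}=\sup_y\|u(t)\|_{L^2(B_1(y))}$ is bounded on the maximal interval of existence. For $0<\tau\leq1$, the kernel of $e^{\tau L}$ satisfies
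$$\|e^{\tau L}w\|_{L^\infty}\leq C\tau^{-a}\|w\|_{\rm ul}.$$
Let $t$ be a time at which $Y=\|u(t)\|_{L^\infty}$ is the maximum of $\|u(\cdot)\|_{L^\infty}$ over $[0,t]$. Since $\||u|^3\|_{\rm ul}\leq CY^2$ on $[0,t]$, Duhamel's formula gives
$$Y\leq C\tau^{-a}+C\tau^{1-a}Y^2\qquad\text{for }0<\tau\leq\min\{1,t\}.$$
If $Y$ is large, then $t$ is bounded from below by local existence, and we may choose $\tau$ so that $C\tau^{1-a}Y=1/2$. We get $Y\leq CY^{a/(1-a)}$. This bounds $Y$, because $a/(1-a)<1$. Hence $u$ is global and bounded, and Theorem \ref{main} applies. \fin

Theorem \ref{general} covers, for instance, the bounded solutions of the quadratic--cubic Swift--Hohenberg equation and of the cubic--quintic Ginzburg--Landau equation, for all values of their coefficients.

\subsection{On the assumption of compact support}\label{slow}

The lower bound does not follow from the instability of $0$ alone. For $u_t=u_{xx}+u-u^3$ one has $c_*=2$. For every $c\in(0,2)$, however, the equation $U''+cU'+U-U^3=0$ has a solution that connects $1$ at $-\infty$ to $0$ at $+\infty$, with an oscillating tail of size $e^{-cz/2}$. The function $U(x-ct)$ is a bounded solution that decays exponentially ahead of the front and invades more slowly than $c_*$. What excludes this behaviour for compactly supported data is Lemma \ref{nonzero}, whose proof uses weights with arbitrarily large exponents.

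\subsection{Open questions}\label{open}

Theorem \ref{main}(ii) shows that the leading edge has amplitude at least $\delta_0$ along a set of times whose gaps are $o(t)$. We have not proved this amplitude at all large times, nor that it persists in the wake. We expect both to hold.

\begin{Conj}
For equation \eqref{SH3} with $N\leq3$, for every datum satisfying \eqref{h0} and every small $\delta>0$, the set $\{x:\ |u(t,x)|\geq\delta\}/t$ converges in the Hausdorff distance to the closed ball of radius $c_*$.
\end{Conj}

The marginal stability conjecture also predicts convergence to a modulated front and the wave number of the pattern behind it. These questions, and the logarithmic correction to the position of the front, are not addressed here.

\end{document}
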